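# The fat minor conjecture for finitely generated groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Georgakopoulos and Papasoglu conjectured that a connected, locally finite, quasi-transitive graph is either quasi-isometric to a planar graph or contains every finite graph as an asymptotic minor. MacManus proved this for finitely presented groups. We prove it for all finitely generated groups and for all accessible quasi-transitive graphs. In the non-planar case we obtain the countably infinite clique as an asymptotic minor.

## 1. Introduction

Let $X$ be a connected graph with path metric $d$. A *$K$-fat model* of a graph $H$ in $X$ consists of connected sets $U_v$, for $v\in V(H)$, and paths $P_{uv}$ from $U_u$ to $U_v$, for $uv\in E(H)$. Any two of these must be more than $K$ apart, unless they correspond to an edge and one of its endpoints. We call $H$ an *asymptotic minor* of $X$ if it has a $K$-fat model for every $K$.

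Asymptotic minors pass from the source to the target of a coarse embedding. So they are quasi-isometry invariants, and make sense for finitely generated groups. Write $K_\omega$ for the countably infinite clique.

**Conjecture** (Georgakopoulos–Papasoglu [GP, Conjecture 9.3], as stated in [M2]). A connected, locally finite, quasi-transitive graph excludes some finite graph as an asymptotic minor if and only if it is quasi-isometric to a planar graph.

### Previous results

For ordinary minors, Thomassen [Th] proved that a one-ended, locally finite, vertex-transitive graph is planar or has a $K_\omega$ minor. By work of Esperet, Giocanti and Legrand-Duchesne [EGL, EG], locally finite quasi-transitive graphs without a $K_\omega$ minor are quasi-isometric to planar graphs. The best coarse results known to me are these.

* MacManus [M2] proved the conjecture for **finitely presented** groups. He notes that the finitely generated case needs a different approach: the splitting theorem he uses fails there, and inaccessible groups exist.
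* Albrechtsen and Hamann [AH] proved that every one-ended, locally finite, quasi-transitive graph has the **half-grid** as an asymptotic minor.
* MacManus [M3] proved in October 2026 that a locally finite quasi-transitive graph which is **quasi-isometric to a graph with no $K_\omega$ minor** is quasi-isometric to a planar graph. This does not yield the conjecture: in general, excluding a fat minor does not give a quasi-isometry to a minor-excluded graph [AD].

### New results

A group is *virtually planar* if a subgroup of finite index has a planar Cayley graph.

**Theorem A.** For a finitely generated group $G$, the following are equivalent.

1. $G$ is virtually planar.
2. $G$ is quasi-isometric to a planar graph.
3. Some finite graph is not an asymptotic minor of $G$.
4. $K_\omega$ is not an asymptotic minor of $G$.

This settles the conjecture for all finitely generated groups. It rests on two independent theorems. The first is the coarse form of Thomassen's theorem.

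**Theorem B.** A connected, locally finite, quasi-transitive, one-ended graph either has $K_\omega$ as an asymptotic minor, or is quasi-isometric to the Euclidean or hyperbolic plane.

**Theorem C.** A finitely generated group with an infinite locally finite subgroup has $K_\omega$ as an asymptotic minor.

A graph is *accessible* if there is a uniform bound on the number of vertices needed to separate two ends.

**Corollary D.** A connected, locally finite, quasi-transitive, accessible graph either has $K_\omega$ as an asymptotic minor or is quasi-isometric to a planar graph.

**Corollary E.** Suppose a finitely generated group coarsely embeds in a connected graph that excludes some countable graph as an induced minor. Then the group is virtually planar.

Theorem A contains the main theorem of [M2], and Corollary E contains the group case of the theorem of [M3] quoted above. I do not settle the conjecture for inaccessible quasi-transitive graphs that are not quasi-isometric to any group.

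### Method

The strategy for Theorem B has parallels with Vavrichek's detection of subgroups by coarse separation [V]. She studies the deep complementary components of neighbourhoods of a subset. If the subset has three sides and its translates do not cross, then each translate owns a private region. Only finitely many such regions fit near a point, and this finiteness produces algebraic structure.

We also use coarse separation, though not her theorem, with random walk trajectories as the separating sets. Three-sided trajectories produce private leaves in an auxiliary tree, and excluding a fat clique bounds the number of leaves (Lemma 3). So typical trajectories are two-sided, and therefore cyclically ordered. Noncrossing, which is a hypothesis in [V], then holds with probability tending to one for distant separators (Lemma 6). This gives a convergence action on a circle.

Ray graphs and pebble pushing are adapted from Bowler et al. [B+], who use them for ordinary minors. Non-intersecting random walks were used as separators in planar graphs in [BCG]. Recognising surface groups through convergence actions goes back to Mess.

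## 2. Conventions and quoted results

We write $N_r(A)$ for the closed $r$-neighbourhood of $A$. A *ray* is a one-way infinite walk that visits each vertex finitely often. We identify walks with their vertex sets when convenient. Two rays $R,R'$ *diverge* if $N_r(R)\cap N_r(R')$ is finite for every $r$.

We use the following results. The graphs in them are connected and locally finite.

**(F1)** (Gromov, Trofimov, Varopoulos; see [W, Theorem 5.11 and Corollary 14.5].) A quasi-transitive graph is either quasi-isometric to a finitely generated nilpotent group, or has volume growth at least $cn^5$. In the second case simple random walk satisfies $p_m(x,y)\le C(1+m)^{-5/2}$ for all $x,y,m$.

**(F2)** [Tu, Ga, CJ] Let $\Lambda\le\mathrm{Homeo}^+(S^1)$. Suppose every sequence of distinct elements of $\Lambda$ has a subsequence that converges to a constant, locally uniformly on the complement of some point. Then $\Lambda$ is conjugate to a Fuchsian group.

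**(F3)** [D] A finitely generated inaccessible group has an infinite locally finite subgroup. By [TW], a finitely generated group is accessible if and only if its Cayley graph is.

**(F4)** (Hall–Kulatilaka [HK], Kargapolov.) An infinite locally finite group has an infinite abelian subgroup.

**(F5)** [HLMR; H, Theorem 1.5] An accessible quasi-transitive graph is an iterated tree amalgamation of finitely many finite or one-ended quasi-transitive graphs, which embed in it quasi-isometrically. Its quasi-isometry type is determined by its number of ends and the set of quasi-isometry types of its one-ended factors.

**(F6)** [M1, Corollary D] A finitely generated group quasi-isometric to a planar graph is virtually planar.

## 3. Coarse ray graphs

In this section $X$ is connected, locally finite and one-ended.

Let $R_1,\dots,R_N$ be pairwise diverging rays. Their *ray graph* $\Gamma(R_1,\dots,R_N)$ has vertex set $\{1,\dots,N\}$. Distinct $i,j$ are adjacent if, for every $r$ and every finite set $B$, some path from $R_i$ to $R_j$ avoids
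$$B\cup\bigcup_{h\ne i,j}N_r(R_h).$$
The ray graph is unchanged if we replace rays by tails, or apply one automorphism of $X$ to all the rays.

**Lemma 1.** Let $\Gamma=\Gamma(R_1,\dots,R_N)$ and $I\subseteq\{1,\dots,N\}$. Distinct $i,j\in I$ are adjacent in $\Gamma(R_h:h\in I)$ if and only if $\Gamma$ has an $i$–$j$ path with no interior vertex in $I$. Moreover, $\Gamma$ is connected.

*Proof.* Suppose $\Gamma$ has such a path, and fix $r$ and $B$. The rays at its interior vertices have tails avoiding $B$ and all $N_r(R_h)$ with $h\in I\setminus\{i,j\}$. Realise its edges by paths in $X$ that avoid these sets and are far enough out to end on those tails. Concatenating along the tails gives the required path from $R_i$ to $R_j$.

Conversely, choose one $r$ and one finite $B$ that witness all non-edges of $\Gamma$. Enlarge $B$ to contain every $N_r(R_a)\cap N_r(R_b)$ with $a\neq b$. Take a path $P$ from $R_i$ to $R_j$ avoiding $N_r(B)$ and all $N_r(R_h)$ with $h\in I\setminus\{i,j\}$.

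List in order the sets $N_r(R_a)$ that $P$ visits. When the list passes from $a$ to $b\ne a$, extend the intervening subpath to $R_a$ and $R_b$ by geodesics of length at most $r$. These geodesics avoid $B$ and lie in $N_r(R_a)$ and $N_r(R_b)$ respectively. So the extended path avoids $B$ and the $r$-neighbourhoods of all other rays, and $ab$ is an edge of $\Gamma$. The list is therefore an $i$–$j$ walk in $\Gamma$ avoiding $I\setminus\{i,j\}$.

Since $X$ is one-ended, the ray graph of any two rays is an edge. Hence $\Gamma$ is connected. ∎

Place $n$ labelled pebbles on distinct vertices of a finite connected graph with at least $n$ vertices. A move slides a pebble to an unoccupied neighbour. Call the graph *$n$-mixing* if, from every placement, any two specified pebbles can be brought to adjacent vertices.

**Lemma 2.** Let $R_1,R_2,\dots$ be pairwise diverging rays, and put $\Gamma_N=\Gamma(R_1,\dots,R_N)$. Suppose that for every $n\ge3$, infinitely many $\Gamma_N$ are $n$-mixing. Then $K_\omega$ is an asymptotic minor of $X$.

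*Proof.* Fix $K$. We maintain a $K$-fat model of a finite graph whose vertices are pebbles. The pebbles occupy distinct rays. The branch set of each pebble consists of a finite connected *core* and a tail of its ray starting in the core. Begin with two pebbles on distant tails of $R_1$ and $R_2$.

At stage $n\ge3$, choose an $n$-mixing $\Gamma_N$ that includes all occupied rays. Put a new pebble on a sufficiently distant tail of an unoccupied ray.

At any moment we can choose tails of $R_1,\dots,R_N$ that are more than $K$ from one another, from all cores and from all edge paths. For occupied rays we choose them inside the tails in use. Given an edge $ab$ of $\Gamma_N$, there is a path $P$ joining the chosen tails of $R_a$ and $R_b$ that is more than $K$ from the other $N-2$ rays, from all cores and from all edge paths. We can use $P$ in two ways.

* If $a$ is occupied and $b$ is not, extend the core along its tail to $P$ and then along $P$. Replace the rest of its tail by the tail of $R_b$ starting at the end of $P$. This realises a pebble move.
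* If both are occupied, extend both cores along their tails to the ends of $P$, and make $P$ an edge path.

Both operations preserve $K$-fatness. Since $\Gamma_N$ is $n$-mixing, finitely many operations supply all missing edges between the $n$ pebbles. Cores only grow and edge paths never change, so in the limit they form a $K$-fat model of $K_\omega$. ∎

**Lemma 3.** Suppose $K_\omega$ is not an asymptotic minor of $X$. Let $R_1,R_2,\dots$ be pairwise diverging rays, and fix $k$. As $N\to\infty$, the proportion of $k$-subsets $I\subseteq\{1,\dots,N\}$ for which $\Gamma(R_i:i\in I)$ is a path or a cycle tends to $1$.

*Proof.* By Lemma 2, there is $n\ge3$ such that $\Gamma_N$ is not $n$-mixing for any large $N$. In a connected graph, unlabelled pebbles can be moved from any placement to any other. Thus $\Gamma_N$ contains neither of the following subgraphs.

* *A tree with at least $n$ leaves.* We could put the pebbles on leaves and then walk any one of them next to any other.
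* *A subdivided claw whose three legs have length at least $n$.* We could put the pebbles on the first leg and empty it one pebble at a time. The two specified pebbles go as far as possible along the second leg, and the others as far as possible along the third.

In particular, all degrees are less than $n$. Take a maximal set of vertices of degree at least $3$ with pairwise disjoint closed neighbourhoods, and let $s$ be its size. Their stars extend to a spanning tree with at least $s+2$ leaves, so $s<n$. By maximality, fewer than $n^3$ vertices have degree at least $3$.

Call a vertex *flat* if it is more than $n$ from every vertex of degree at least $3$. The number of non-flat vertices is bounded independently of $N$.

Let $I$ consist of flat vertices, and suppose $i$ has three neighbours in $\Gamma(R_h:h\in I)$. Since $i$ has degree at most $2$ in $\Gamma_N$, two of the three paths given by Lemma 1 begin with the same edge. Let $j,j'$ be their other ends. Each of $i,j,j'$ has degree one in the union of these two paths, so the union contains a subdivided claw with these leaves. By flatness its legs are longer than $n$, a contradiction.

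So $\Gamma(R_h:h\in I)$ is connected with maximum degree at most $2$. ∎

## 4. Proof of Theorem B

Let $X$ be as in Theorem B, and assume that $K_\omega$ is not an asymptotic minor of $X$.

### 4.1 The nilpotent case

Suppose $X$ is quasi-isometric to a finitely generated nilpotent group, which we may take to be torsion-free. If its Hirsch length is at most $2$, one-endedness makes it $\mathbb Z^2$, and we are done.

Otherwise, take a central series with infinite cyclic factors. Its third term from the bottom is a group $H=\langle x,y,z\rangle$, with $z$ central of infinite order and a quotient map $\pi:H\to H/\langle z\rangle=\mathbb Z^2$.

Given $K$, put $v_i=((K+1)i,0)$ and $U_i=\pi^{-1}(v_i)$. For each pair $i<j$ in turn, join $v_i$ to $v_j$ by a path in $\mathbb Z^2$ that is more than $K$ from every other $v_h$. Lift it to $H$, and translate the lift by a power of $z$ so that it is more than $K$ from all earlier lifts. This gives a $K$-fat $K_\omega$ in $H$. Since $H$ coarsely embeds in $X$, we have a contradiction.

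By (F1), we may now assume that $p_m(x,y)\le C(1+m)^{-5/2}$.

### 4.2 Random rays

Let $\mathbb P_x$ be the law of simple random walk started at $x$. By transience, the walk is almost surely a ray.

**Lemma 4.** Independent walks $W,W'$ from $x,y$ almost surely diverge. Moreover, for each $r$ there is $C_r$, independent of $x,y$, with
$$\Pr\big(d(W,W')\le r\big)\le C_r\,(1+d(x,y))^{-1/2}.$$

*Proof.* Let $\Delta$ be the maximum degree. Reversibility gives $p_j(y,v)\le\Delta p_j(v,y)$. If $d(u,v)\le r$, then $\Delta^r\sum_{h\le r}p_h(u,v)\ge1$. So the expected number of pairs $(i,j)$ with $d(W_i,W'_j)\le r$ is at most
$$\Delta^{r+1}\sum_{i,j\ge0}\sum_{h\le r}p_{i+h+j}(x,y)\le(r+1)\Delta^{r+1}\sum_{m\ge d(x,y)}(m+1)p_m(x,y).$$
This is at most $C_r(1+d(x,y))^{-1/2}$, and both claims follow. ∎

Fix a probability measure $\mathbb P=\sum_xc_x\mathbb P_x$ with all $c_x>0$. "Almost every" refers to $\mathbb P$ and its powers. The group $G=\mathrm{Aut}(X)$ preserves the null sets of $\mathbb P$. Ray graphs are Borel functions of the rays, since their definition quantifies only over countable sets.

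Apply Lemma 3 to an i.i.d. sequence with law $\mathbb P$. The expected proportion in that lemma does not depend on $N\geq k$, so it equals $1$. Thus **the ray graph of almost every $k$-tuple is a path or a cycle.**

For $k\ge3$, define a cycle $C(w_1,\dots,w_k)$ as follows. It is the ray graph if that is a cycle, and otherwise it is the ray graph with its two ends joined. By Lemma 1, these unoriented cyclic orders are compatible with passing to subtuples.

### 4.3 An action on the circle

**Lemma 5.** There are a measurable map $\theta$ from walks to $S^1=\mathbb R/\mathbb Z$ and a homomorphism $\rho:G\to\mathrm{Homeo}(S^1)$ such that:

1. For almost every tuple, $C(w_1,\dots,w_k)$ is the unoriented cyclic order of $\theta(w_1),\dots,\theta(w_k)$.
2. Each measure $\nu_x=\theta_*\mathbb P_x$ is equivalent to Lebesgue measure.
3. $\rho(g)_*\nu_x=\nu_{gx}$ for all $g$ and $x$.

*Proof.* By Fubini's theorem, fix rays $a,b,c$ such that $C(a,b,c,w_1,\dots,w_k)$ is defined for every $k$ and almost every $(w_1,\dots,w_k)$. Orient these cycles so that $a,b,c$ occur in that order.

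Write $w\prec w'$ if $C(a,b,c,w,w')$ is defined and, starting from $a$, meets $w$ before $w'$. Put
$$\theta(w)=\mathbb P\{w':w'\prec w\}.$$

Let $w_1,w_2,\dots$ be i.i.d. Almost surely $\prec$ orders them linearly. By the law of large numbers, $\theta(w_i)$ is the limiting proportion of terms preceding $w_i$. The rank of $w_1$ among the first $N$ terms is uniform, so $\theta(w_1)$ is uniform on $[0,1]$. Hence the $\theta(w_i)$ are almost surely distinct and ordered in the same way as the $w_i$. This proves (1).

Deleting the first step of $w$ does not change $\theta(w)$. So $\nu_x$ is the average of $\nu_y$ over the neighbours $y$ of $x$. As $X$ is connected, all the $\nu_x$ have the same null sets. Since $\sum c_x\nu_x$ is Lebesgue measure, (2) follows.

Fix $g\in G$. Almost surely $(\theta(w_i))$ and $(\theta(gw_i))$ are dense sequences of distinct points with the same unoriented cyclic order. So a unique homeomorphism carries the first sequence to the second. It is already determined by the terms with $i\ge2$. Fixing these terms and applying Fubini's theorem, we obtain a homeomorphism $\rho(g)$ with
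$$\theta(gw)=\rho(g)\theta(w)\quad\text{for almost every }w.$$
This identity determines $\rho(g)$ uniquely. It follows that $\rho$ is a homomorphism and that (3) holds. ∎

### 4.4 Distant separators do not cross

Two pairs of points of $S^1$ *link* if the four points are distinct and alternate. Two pairs of walks link if their $\theta$-images do. Fix a vertex $o$.

**Lemma 6.** Take four independent walks, $R,R'$ from $o$ and $w,w'$ from $y$. The probability that $(R,R')$ and $(w,w')$ link tends to $0$ as $d(o,y)\to\infty$.

*Proof.* Put $Y_r=N_r(R\cup R')$. We first show that there is a separation scale depending only on $(R,R')$.

*Claim.* For almost every $(R,R')$ there is an integer $r$ such that almost every pair linking $(R,R')$ has its two tails in different components of $X\setminus Y_r$.

A ray diverging from $R$ and $R'$ has a tail in one component of $X\setminus Y_r$, for each $r$. Call two such rays *equivalent* if these components agree for all $r$. Every finite set lies in some $Y_r$. Hence diverging rays $w,w'$ are equivalent exactly when they are adjacent in $\Gamma(R,R',w,w')$. In particular, almost every pair linking $(R,R')$ is inequivalent.

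Take an i.i.d. sequence $w_1,w_2,\dots$. A path or cycle with two vertices deleted has at most three components. By Lemma 1, among any four of the $w_i$ there are almost surely two equivalent ones. So the $w_i$ fall into at most three classes, and a single $Y_r$ separates the tails of all inequivalent $w_i$.

Consequently, for almost every $(R,R')$ there is a fixed $r$ such that, with positive probability, $Y_r$ separates the tails of every pair $(w_{2i-1},w_{2i})$ that links $(R,R')$. These pairs are i.i.d., so the probability of failure for a single pair is zero. This proves the claim.

Let $r(R,R')$ be the least such $r$. If $w,w'$ both start at $y$, their union is connected. So if they link $(R,R')$, one of them almost surely meets $Y_{r(R,R')}$. By Lemma 4, for each $r_0$ the linking probability is at most
$$\Pr\big(r(R,R')>r_0\big)+4C_{r_0}(1+d(o,y))^{-1/2}.$$
The first term does not depend on $y$. Let $d(o,y)\to\infty$, and then $r_0\to\infty$. ∎

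**Lemma 7.** If $d(o,y_m)\to\infty$, then every weak limit point of $(\nu_{y_m})$ is a point mass.

*Proof.* Otherwise some limit gives positive mass to two open arcs $I,J$ with disjoint closures. Let $I',J'$ be the two arcs between them. The linking probability in Lemma 6 is at least
$$\nu_o(I')\,\nu_o(J')\,\nu_{y_m}(I)\,\nu_{y_m}(J).$$
This is bounded away from zero along a subsequence, a contradiction. ∎

### 4.5 The convergence action

Put $\Lambda=\rho(G)$, and write $G_x$ for the stabiliser of a vertex $x$.

*The group $\rho(G_o)$ is finite.* It preserves $\nu_o$. So if we measure arc length by $\nu_o$, it consists of rotations and reflections. By Lemma 7 there are a vertex $y$ and an arc $I$ of length less than $1/10$ with $\nu_y(I)>1/2$. Each element of $\rho(G_o\cap G_y)$ preserves $\nu_y$, so it maps $I$ to an arc meeting $I$. A group of rotations with this property is trivial. Thus $|\rho(G_o\cap G_y)|\le2$. By local finiteness, $G_o\cap G_y$ has finite index in $G_o$.

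*The group $\Lambda$ is finitely generated and quasi-isometric to $X$.* Let $M=\ker\rho$. The orbit $Mo$ lies in $\{y:\nu_y=\nu_o\}$, which is finite by Lemma 7. Since $M$ is normal and $G$ has finitely many vertex orbits, the $M$-orbits have uniformly bounded diameter. So the locally finite graph $M\backslash X$ is quasi-isometric to $X$. The group $\Lambda$ acts on it with finitely many orbits. One vertex stabiliser is $\rho(G_o)$, so all are finite. The Švarc–Milnor lemma now applies.

*The group $\Lambda$ has the convergence property.* Let $f_m=\rho(g_m)$ be distinct. Since $\rho(G_o)$ is finite, $d(o,g_m^{\pm1}o)\to\infty$. By Lemma 7 we may pass to a subsequence with
$$(f_m)_*\nu_o\to\delta_\alpha,\qquad (f_m^{-1})_*\nu_o\to\delta_\beta.$$
Let $J$ be a nondegenerate closed arc not containing $\beta$. Then $\nu_o(f_mJ)\to0$, so the diameter of the arc $f_mJ$ tends to $0$. For each neighbourhood $V$ of $\alpha$ we have $\nu_o(f_m^{-1}V)\to1$, so $f_mJ$ eventually meets $V$. Hence $f_m\to\alpha$ uniformly on $J$.

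By (F2), a subgroup of index at most two in $\Lambda$ is Fuchsian. It is finitely generated and one-ended. Finitely generated Fuchsian groups that are not cocompact are virtually free, so it is cocompact. Thus $X$ is quasi-isometric to the hyperbolic plane. This proves Theorem B. ∎

## 5. Proof of Theorem C

Let $X$ be a Cayley graph of the group, with the group acting on the left. Let $b(r)$ be the size of a ball of radius $r$, and fix $K\ge1$.

By (F4), there is an infinite, locally finite, abelian subgroup $L$. An abelian group of bounded exponent is a direct sum of cyclic groups. So we may assume that either

* $L$ has elements of arbitrarily large order, or
* $L$ is an infinite-dimensional vector space over $\mathbb F_p$, for some prime $p$.

Let $F_1\le F_2\le\cdots$ be finite subgroups with union $L$.

We will construct infinitely many rays, pairwise more than $K$ apart, that follow $L$-translates of one geodesic ray. We then connect them by detours that return to $L$.

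### 5.1 A ray with detours

**Lemma 8.** There is a geodesic ray $\gamma$ from $1$ with $d(\gamma(t),L)=t$ for all $t$. Moreover, for each $a\ge1$ there is a walk $\tau_a$ from some $\gamma(t_a)$ to some $g_a\in L$ such that
$$d(1,\tau_a)\ge a,\qquad d(\tau_a(s),F_a\gamma)\ge\min(s,a)\quad\text{for all }s.$$

*Proof.* Let $g$ be a shortest element of $L\setminus F_j$, with length $\lambda$, and let $\sigma_j$ be a geodesic from $1$ to $g$. Then $\lambda\to\infty$ as $j\to\infty$.

For $s\le\lambda/2$ we have $d(\sigma_j(s),L)=s$. Indeed, suppose $h\in L$ and $d(\sigma_j(s),h)<s$. Then both $h$ and $h^{-1}g$ are shorter than $\lambda$. Both therefore lie in $F_j$, and so does $g$, a contradiction. By local finiteness, a subsequence of the $\sigma_j$ converges to a ray $\gamma$ as required.

Fix $a$, and take some $\sigma=\sigma_j$ that agrees with $\gamma$ up to a large time $n$. The set $L\cap N_a(F_a\gamma)$ is finite, so for large $n$ the endpoint of $\sigma$ lies outside $N_a(F_a\gamma)$. Let $z$ be the last vertex of $\sigma$ in $N_a(F_a\gamma)$. Then $d(z,F_a\gamma)=a$ and $d(1,z)\ge n$.

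Let $f\gamma(t_a)$, with $f\in F_a$, be a point of $F_a\gamma$ nearest to $z$. Follow a geodesic from this point to $z$, and then the rest of $\sigma$. Let $\tau_a$ be the translate of this walk by $f^{-1}$. The second inequality holds by construction, and the first holds if $n$ is large. ∎

### 5.2 A dodging lemma

A translate of $\gamma$ may come close to rays already built. We can switch to another translate, but switching creates new opportunities for collision. The next lemma handles both problems. Angle brackets denote linear span.

**Lemma 9.** Given a prime $p$ and integers $k,C\ge1$, there is $m$ with the following property. Let $E$ be a finite $\mathbb F_p$-vector space with $\dim E>m$. Suppose we are given:

* vectors $s_1,s_2,\dots\in E$;
* nonempty affine subspaces $O_0,O_1,\dots$ of dimension less than $k$, with $O_u+\langle s_u\rangle=O_{u-1}+\langle s_u\rangle$;
* subsets $\Psi,\Psi_1,\Psi_2,\dots$ of $E$, each of size at most $C$.

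Then there are $x_0,x_1,\dots\in E\setminus\Psi$ such that for all $u\ge1$:

1. $x_u-x_{u-1}\in\langle s_u\rangle$;
2. $x_u\notin O_u+\langle s_u\rangle$;
3. if $x_u\ne x_{u-1}$, then $x_u\notin\Psi_u$.

*Proof.* Choose $m>k$ with $p^{m-k}\ge16(2m+1)C$.

For an interval $I$ of positive integers, let $A(I)=\langle s_u:u\in I\rangle$. The affine space $B(I)=O_u+A(I)$ is the same for all $u\in I\cup\{\min I-1\}$. Extending $I$ by one index raises its dimension by at most one.

So we can cut the positive integers greedily into consecutive finite intervals $I_1,I_2,\dots$ with $\dim B(I_j)=m$, possibly followed by one infinite interval with $\dim B(I_j)<m$. Write $A_j=A(I_j)$ and $B_j=B(I_j)$. If $I_j$ is finite, then $|A_j|\ge p^{m-k}$.

Call $u\in I_j$ a *pivot* if $s_u$ is not in the span of the earlier vectors of $I_j$. There are at most $m$ pivots, and their vectors form a basis of $A_j$. A starting point $x\in E$ and a vector $a=\sum\lambda_vs_v\in A_j$, written in this basis, determine a *route* from $x$ to $x+a$:
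$$x_u=x+\sum_{\text{pivots }v\le u}\lambda_vs_v\qquad(u\in I_j).$$
Every route satisfies (1). It satisfies (2) if $x\notin B_j$.

Call the route *bad* if $x\in\Psi$, or if $x_u\in\Psi\cup\Psi_u$ for some pivot $u$. A route that is not bad avoids $\Psi$ and satisfies (3).

For fixed $a$, at most $(2m+1)C$ starting points give a bad route. Call $x$ *$j$-poor* if at least a quarter of the $a\in A_j$ give bad routes from $x$. By double counting, there are at most
$$4(2m+1)C\le p^{m-k}/4$$
$j$-poor points. Call $x$ *$j$-good* if $x\notin B_j$ and $x$ is not $j$-poor. A $1$-good point exists because $|B_1|\le|E|/2$.

Let $x$ be $j$-good, with $I_j$ finite. We claim that $x+A_j\not\subseteq B_{j+1}$. Otherwise $B_{j+1}$ is invariant under translation by $A_j$. It also contains $O_{\max I_j}$, so it contains $B_j$. Dimensions then force $B_{j+1}=B_j$, giving $x\in B_j$, a contradiction.

Hence $x+a\in B_{j+1}$ for at most half of the $a\in A_j$. Fewer than a quarter of the $a$ give bad routes, and at most a quarter make $x+a$ a $(j+1)$-poor point. So some route from $x$ is not bad and ends at a $(j+1)$-good point.

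Continue inductively. On an infinite last interval, use any route that is not bad. ∎

### 5.3 Many distant rays

Let $y:\mathbb N\to L$ have finite image, and put $q(t)=y(t)\gamma(t)$. Suppose $d(q(t),q(t+1))\le D$ for all $t$. Joining consecutive points by geodesics gives a ray $Q$, which we call a *shadow with step bound $D$*. For a shadow $Q_i$ we write $y_i,q_i$ for the corresponding functions.

For such a shadow and any $e\in L$,
$$d(e\gamma(t),Q)\le c\quad\Longrightarrow\quad d(e\gamma(t),q(t))\le(c+D)(D+1).\tag{$*$}$$
Indeed, $e\gamma(t)$ is within $c+D$ of some $q(t')$. Comparing distances to $L$ gives $|t-t'|\le c+D$, so $d(q(t),q(t'))\le D(c+D)$.

Put $R(D)=2(K+D)(D+1)$.

**Lemma 10.** Let $Q_1,\dots,Q_k$ be shadows and let $T\subseteq\mathbb N$ be infinite. There are a shadow $Q$, a common step bound $D$ for $Q,Q_1,\dots,Q_k$, and an infinite $T'\subseteq T$ such that, for all $i\le k$,
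$$d(Q,Q_i)>K,\qquad d(q(t),q_i(t))>R(D)\quad\text{for }t\in T'.$$

*Proof.* For shadows with common step bound $D$, applying $(*)$ with $c=K+D$ gives:

$(**)$ If $d(q(t),q_i(t))>R(D)$, then the segment of $Q$ from $q(t)$ to $q(t+1)$ is more than $K$ from $Q_i$.

Let $D_0$ be a common step bound for $Q_1,\dots,Q_k$.

*Case 1: $L$ has elements of arbitrarily large order.* Put $D=D_0$. The torsion elements of length at most $R(D)$ have bounded order, say at most $M$. Since $L$ is abelian and the $y_i$ have finite image, there is $x\in L$ such that every $y_i(t)^{-1}x$ has order greater than $M$.

The conjugate $\gamma(t)^{-1}y_i(t)^{-1}x\gamma(t)$ then has length greater than $R(D)$. That is, $d(x\gamma(t),q_i(t))>R(D)$ for all $t$. By $(**)$ we may take $Q=x\gamma$ and $T'=T$.

*Case 2: $L$ is an $\mathbb F_p$-vector space.* Write $L$ additively, and set
$$r=(K+1+D_0)(D_0+1),\qquad D=1+p\,r\,b(r),\qquad C=k\,b(R(D))\,p^{b(r)}.$$
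Take $m$ from Lemma 9. Let $E\le L$ be a finite subspace of dimension greater than $m$ that contains all values of the $y_i$. Define
$$S_c(t)=\{e\in E:d(\gamma(t),e\gamma(t))\le c\},\qquad V(t)=\langle S_r(t)\rangle,$$
$$\Phi(t)=\bigcup_{i\le k}\big(y_i(t)+S_{R(D)}(t)\big).$$

The action is free, so $|S_c(t)|\le b(c)$ and $|\Phi(t)+V(t)|\le C$. Displacement of $\gamma(t)$ is subadditive, so $V(t)\subseteq S_{D-1}(t)$. Since $E$ is finite, $\Phi(t)$ takes a constant value $\Psi$ on some infinite $T'\subseteq T$.

Form a sequence $s_1,s_2,\dots$ by concatenating blocks indexed by $t=0,1,\dots$. Block $t$ first lists $S_r(t)$. It then lists the $k$ vectors $y_i(t+1)-y_i(t)$, which also lie in $S_r(t)$.

Place $k$ markers at $y_1(0),\dots,y_k(0)$. Move marker $i$ from $y_i(t)$ to $y_i(t+1)$ at its entry in the second part of block $t$. Let $O_u$ be the affine hull of the markers after entry $u$. Then $O_u+\langle s_u\rangle=O_{u-1}+\langle s_u\rangle$. For $u$ in block $t$, put $\Psi_u=\Phi(t)+V(t)$.

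Apply Lemma 9, and let $y(t)$ be the term of $(x_u)$ just before block $t$. Then $y(t+1)-y(t)\in V(t)$, so $y$ defines a shadow $Q$ with step bound $D$. For $t\in T'$ we have $y(t)\notin\Psi=\Phi(t)$, which is the second assertion.

For the first assertion, consider the segment of $Q$ from $q(t)$ to $q(t+1)$.

* Suppose $x_u\ne x_{u-1}$ for some $u$ in block $t$. Then $x_u\notin\Phi(t)+V(t)$ and $x_u-y(t)\in V(t)$. So $y(t)\notin\Phi(t)$, and $(**)$ applies.
* Otherwise the segment is a single edge. Condition (2) of Lemma 9, on the first part of the block, gives $y(t)-y_i(t)\notin S_r(t)$ for every $i$. By $(*)$, applied to $Q_i$ with step bound $D_0$, we get $d(q(t),Q_i)>K+1$.

In both cases the segment is more than $K$ from every $Q_i$. ∎

### 5.4 The clique

Start with $Q_1=\gamma$ and $T_1=\{t_a:a\ge1\}$, which is infinite because $t_a\ge a$. Repeated use of Lemma 10 gives shadows $Q_1,Q_2,\dots$, pairwise more than $K$ apart, and infinite sets $T_1\supseteq T_2\supseteq\cdots$. It also gives common step bounds $D_j$ for $Q_1,\dots,Q_j$ such that
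$$d(q_i(t),q_j(t))>R(D_j)\qquad(i<j,\ t\in T_j).\tag{$\dagger$}$$

**Claim.** Let $i<j$ and let $Z$ be finite. Some path from $Q_i$ to $Q_j$ avoids $Z$ and all $N_K(Q_h)$ with $h<j$, $h\ne i$.

*Proof.* Let $E$ be the finite subgroup generated by the values of $y_1,\dots,y_j$. Take $a$ large with $t=t_a\in T_j$. In particular, assume $E\le F_a$ and $a>K+\max(D_2,\dots,D_j)$. Concatenate

* the walk $y_i(t)\tau_a$,
* a geodesic from $y_i(t)g_a$ to $y_j(t)g_a$, and
* the reverse of $y_j(t)\tau_a$.

This is a walk from $q_i(t)$ to $q_j(t)$. Since $L$ is abelian, the middle geodesic has length $d(y_i(t),y_j(t))\le\operatorname{diam}E$. As $d(1,\tau_a)\ge a$, the whole walk avoids any given finite set once $a$ is large.

The middle geodesic lies within $\operatorname{diam}E$ of $L$. Only finitely many points of $N_K(Q_h)$ are that close to $L$. So for large $a$ the middle geodesic avoids $N_K(Q_h)$ for all $h<j$.

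For the outer parts, let $\ell\in\{i,j\}$, and suppose $y_\ell(t)\tau_a(s)$ is within $K$ of $Q_h$, where $h<j$ and $h\ne i$. Put $D=D_{\max(h,\ell)}$. Since $Q_h\subseteq N_D(F_a\gamma)$, we have $d(\tau_a(s),F_a\gamma)\le K+D<a$. Lemma 8 gives $s\le K+D$, so $d(q_\ell(t),Q_h)\le2K+D$. Now $(*)$ gives $d(q_\ell(t),q_h(t))\le R(D)$, contradicting $(\dagger)$. ∎

Build the model in stages. At stage $j$, let $U_j$ be a tail of $Q_j$ that is more than $K$ from the finitely many edge paths already chosen. For each $i<j$ in turn, use the Claim to choose $P_{ij}$. Take $Z$ to contain the $K$-neighbourhoods of all earlier edge paths and the discarded initial segments of $Q_i$ and $Q_j$.

The result is a $K$-fat model of $K_\omega$. Since $K$ was arbitrary, Theorem C follows. ∎

## 6. Proofs of Theorem A and the corollaries

**Proof of Corollary D.** Suppose $K_\omega$ is not an asymptotic minor of the graph $X$. If $X$ has zero or two ends, it is quasi-isometric to a point or a line. If it has one end, apply Theorem B.

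Otherwise $X$ has infinitely many ends. Its one-ended factors in (F5) embed quasi-isometrically, so none has $K_\omega$ as an asymptotic minor. By Theorem B, each is quasi-isometric to $\mathbb Z^2$ or to the genus-two surface group $\Sigma$. By (F5), $X$ is quasi-isometric to one of
$$F,\qquad F*\mathbb Z^2,\qquad F*\Sigma,\qquad F*\mathbb Z^2*\Sigma,$$
where $F$ is free of rank two. All four groups have planar Cayley graphs. ∎

**Proof of Theorem A.** The implications (1)⇒(2) and (3)⇒(4) are immediate. For (2)⇒(3), note that $K_5$ is not an asymptotic minor of a planar graph.

Assume (4). By Theorem C, $G$ has no infinite locally finite subgroup. By (F3), its Cayley graph is accessible. Corollary D gives (2), and (F6) then gives (1). ∎

**Proof of Corollary E.** Suppose the group is not virtually planar. By Theorem A, $K_\omega$ is an asymptotic minor of the group, and hence of the target graph. Discarding branch sets and edge paths gives a $1$-fat model of any countable graph $H$ in the target.

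Shorten each edge path so that only its ends lie in branch sets, and add its interior to one of those two sets. Two of the resulting sets are adjacent exactly when the corresponding vertices of $H$ are. So every countable graph is an induced minor of the target, a contradiction. ∎
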